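\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\p}{{\mathbb P}}
\newcommand{\e}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\om}{\omega}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Gapped alignments seen from their supremum]{Gapped sequence alignments seen from their supremum and the Gumbel law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the optimal local alignment score of two independent random sequences with a fixed affine gap penalty. We prove the conjectured Gumbel law $\exp(-Kmne^{-\lambda x})$ under a gapped version of the entropy condition of Dembo, Karlin and Zeitouni. The condition is verified for all sufficiently large gap opening penalties and for standard nucleotide scoring schemes. The main step shows that the intensity of high peaks of the score is asymptotically exponential, with a constant that factorizes over the two ends of the alignment.
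\end{abstract}

\maketitle

\section{Introduction}
Let $H_{m,n}$ be the optimal local alignment score~\cite{SW} of two independent i.i.d.\ sequences of lengths $m$ and $n$. When gaps are forbidden and scores are integers, the formula of Karlin and Altschul~\cite{KA} reads
\begin{equation}\label{eq:KA}
\p(H_{m,n}<x)\approx\exp(-Kmne^{-\lambda x}),\qquad x\in\Z.
\end{equation}
It was proved under an entropy condition in~\cite{DKZ}, and extended to Markov chains in~\cite{Han}. It has long been conjectured that~\eqref{eq:KA}, with other constants, survives when gaps are allowed at a fixed cost, see~\cite{WV,AG}. The significance levels reported by gapped BLAST~\cite{BLAST} rest on this conjecture.

With gaps, $H_{n,n}$ has a linear and a logarithmic phase~\cite{AW}, and in the latter $H_{n,n}/\log n$ converges~\cite{Zh}. The exponent $\lambda$ is the root of a limiting cumulant function; see~\cite{Bu} for the prediction and~\cite{GY} for a proof on the logarithmic scale. Upper bounds on the tail are given in~\cite{Ch}. The closest work is that of Siegmund and Yakir~\cite{SY}, who obtain sharp tail approximations when the number of gaps is bounded or the cost of a gap grows with the threshold. We know of no earlier proof of~\eqref{eq:KA} for a fixed affine penalty and an unrestricted number of gaps.

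Here we prove~\eqref{eq:KA} in the logarithmic phase under condition (E) below, the gapped counterpart of the condition in~\cite{DKZ}. An explicit criterion shows that (E) holds for every sufficiently large fixed gap opening penalty, and for three common nucleotide schemes with uniform letters. We do not show that (E) holds in the whole logarithmic phase.

Like Engelke and Ivanovs~\cite{EI}, we take the viewpoint of the supremum. They tilt a L\'evy process at the root $\nu$ of its Laplace exponent and view the path from its supremum, where it splits into two independent conditioned parts. As a result, peaks occur with intensity $C_0\,\mathrm dt\,e^{-\nu v}\mathrm dv$, and $C_0$ is a product of two ladder factors. Theorem~\ref{thm:main} is the corresponding statement for alignments. Tilting is also central to~\cite{DKZ,SY}. The difficulty is the splitting: there is no Markov property, since a competing alignment may pair the past of one sequence with the future of the other. We show that distant competitors are exponentially unlikely, and that a short word common to both sequences captures all the nearby ones. A sparse selection of such words then gives a renewal equation with a polynomially small error. The use of patterns goes back to Kesten~\cite{Ke}, and deriving sharp asymptotics from cut points is the method of Ornstein--Zernike theory, see e.g.~\cite{CI}.

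Section~\ref{sec:main} contains the two theorems and the examples, and deduces the Gumbel law from the factorization. The factorization itself is proved in Section~\ref{sec:proofs}. Section~\ref{sec:rest} comments on the role of (E).

\section{Main results}\label{sec:main}
\subsection{Two random sequences}
Let $X_i,Y_j$, $i,j\in\Z$, be independent letters whose common law $\mu$ has full support on a finite alphabet of size at least two. Fix a symmetric integer matrix $\sigma(a,b)$ and integers $\Delta\ge0$, $\delta\ge1$.

A \emph{path} $\pi$ from $v$ to $w$ in $\Z^2$ has steps $(1,1),(1,0),(0,1)$. It uses the letters $X_i$, $v_1<i\le w_1$, and $Y_j$, $v_2<j\le w_2$. A diagonal step ending at $(i,j)$ \emph{matches} $X_i$ with $Y_j$. The score $S(\pi)$ is the sum of $\sigma(X_i,Y_j)$ over the matches, minus $\Delta+\delta k$ for each maximal run of $k$ unmatched letters in either sequence. For $v\le w$ (coordinatewise) let $G(v,w)$ be the largest score of a path from $v$ to $w$, and put
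\[H_{m,n}=\max\{G(v,w):0\le v\le w\le(m,n)\}.\]
We write $|v|=v_1+v_2$ for $v\ge0$, and measure distances in the maximum norm $\|\cdot\|$. For a pair $\om$ of possibly empty words, $G(\om)$, $|\om|$ and $\mu(\om)$ denote its optimal score, its number of letters and its probability. Pairs are concatenated componentwise. Note that
\begin{equation}\label{eq:cut}
0\le S(\pi\pi')-S(\pi)-S(\pi')\le2\Delta,
\end{equation}
and that the middle term vanishes if $\pi$ ends with a match. Thus $G$ is superadditive. It is also Lipschitz in $(v,w)$, because adding or removing one letter changes it by a bounded amount. The symbols $c,C$ stand for positive constants that may change from line to line.

Define
\[Z_v(\theta)=\e e^{\theta G(0,v)},\qquad \Lambda(\theta)=\sup_{v\ge0,\,v\ne0}|v|^{-1}\log Z_v(\theta),\qquad\theta\ge0.\]
Our first two assumptions are as follows.
\begin{itemize}
\item[(A)] $\sigma(a,a)>\max\{0,\sigma(a,b)\}$ for all $a\neq b$, and there are pairs $V_0,V_1$ with $G(V_1)=G(V_0)+1$.
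\item[(L)] $\Lambda(\theta)<0$ for some $\theta>0$.
\end{itemize}
The second part of (A) is clearly needed for~\eqref{eq:KA} to hold at all integers. By symmetry, superadditivity and the bounded differences inequality, (L) is equivalent to $\lim\e G(0,(n,n))/n<0$, which is the logarithmic phase of~\cite{AW}. The function $\Lambda$ is finite and convex, vanishes at $0$ and tends to infinity. Hence it has a unique root $\lambda>0$, and
\begin{equation}\label{eq:Z}
Z_v(\lambda)\le1,\qquad Z_v(\lambda/2)\le e^{-c|v|}.
\end{equation}
The third assumption limits how much of a high score can be due to the composition of one sequence alone.
\begin{itemize}
\item[(E)] For some $q>1$ and $\theta=\lambda\frac{q+1}{2q}$ we have $\big\|\e(e^{\theta G(0,v)}\mid X)\big\|_{L^q}\le Ce^{-c|v|}$ for all $v\ge0$.
\end{itemize}

\subsection{The score seen from its supremum}
Among several maximizers we call the lexicographically smallest one the \emph{first}. For $z\ge0$, $\rho\geq0$ and $i,j\in\{0,1\}$ let $E^{ij}(z,\rho)$ be the event that $(0,z)$ is the first maximizer of $G(v,w)$ subject to $v\le w$, $\|v\|\le i\rho$ and $\|w-z\|\le j\rho$. So $i=1$ says that the start cannot be improved, and $j=1$ says this of the end. For integers $s\ge1$ put
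\[p^{ij}(s)=\sum_{z\ge0}\p\big(G(0,z)=s,\ E^{ij}(z,\sqrt s)\big).\]
On the event appearing in $p^{11}(s)$ we call $(0,z)$ a \emph{peak} of height $s$, and we extend this notion by translation. Thus $p^{11}(s)$ is the intensity of peaks of height $s$ per lattice site.

\subsection{A factorization of the intensity}
\begin{theorem}\label{thm:main}
Assume {\rm(A), (L)} and {\rm(E)}. There are $\kappa>0$ and $\kappa_-,\kappa_+\in(0,1]$ such that, as $s\to\infty$,
\[p^{ij}(s)=\big(\kappa\,\kappa_-^i\kappa_+^j+O(s^{-c})\big)e^{-\lambda s},\qquad i,j\in\{0,1\}.\]
\end{theorem}

\begin{corollary}\label{cor:box}
Under the same assumptions, as $x\to\infty$ through the integers and with $D=x^2$,
\begin{equation}\label{eq:K}
\p(H_{D,D}\ge x)\sim KD^2e^{-\lambda x},\qquad\text{where}\quad K=\frac{\kappa\,\kappa_-\kappa_+}{1-e^{-\lambda}}.
\end{equation}
\end{corollary}
Both proofs are given in Section~\ref{sec:renewal}.

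\subsection{Examples}
Suppose that $\e\sigma(X_1,Y_1)<0$, and let $\lambda_0>0$ solve $\e e^{\lambda_0\sigma(X_1,Y_1)}=1$. Put
\[\varphi_\theta(a)=\e e^{\theta\sigma(a,Y_1)},\qquad \Gamma_\theta=\frac{e^{-\theta(\Delta+\delta)}}{1-e^{-\theta\delta}}.\]
\begin{prop}\label{prop:crit}
Suppose that the first part of {\rm(A)} holds and that for some $\theta\in(\lambda_0/2,\lambda_0)$ and $q_0=\lambda_0/(2\theta-\lambda_0)$,
\begin{equation}\label{eq:crit}
\|\varphi_\theta\|_{L^{q_0}(\mu)}(1+\Gamma_\theta)^2<1.
\end{equation}
Then {\rm(L)} and {\rm(E)} hold.
\end{prop}
\begin{proof}
An alignment with $r$ matches is specified by $2(r+1)$ gap lengths, possibly zero. For a fixed alignment, the $L^{q_0}$ norm of $\e(e^{\theta S}\mid X)$ is $\|\varphi_\theta\|_{q_0}^r$ times the exponential of $-\theta$ times the gap costs. By Minkowski's inequality,
\[\sum_{v\ge0}\big\|\e(e^{\theta G(0,v)}\mid X)\big\|_{q_0}\le\sum_{r\ge0}\|\varphi_\theta\|_{q_0}^r(1+\Gamma_\theta)^{2r+2}.\]
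As~\eqref{eq:crit} is strict, this computation still gives a finite sum with an extra factor $e^{c|v|}$ for small $c$. So $Z_v(\theta)\le Ce^{-c|v|}$, and $Z_v^k\le Z_{kv}$ yields $\Lambda(\theta)<0$. Moreover $\e e^{\lambda\sigma(X_1,Y_1)}\le Z_{(1,1)}(\lambda)\le1$. Hence $\theta<\lambda\le\lambda_0$, and (E) holds with $q=\lambda/(2\theta-\lambda)\in(1,q_0]$.
\end{proof}

\subsubsection{Large gap opening penalties}
Let $\mu^*(a,b)=\mu(a)\mu(b)e^{\lambda_0\sigma(a,b)}$, with marginal $\mu_1^*$, and let $\mathcal H$ denote relative entropy. With $\theta=\lambda_0\frac{q+1}{2q}$, the function $q\mapsto\log\|\varphi_\theta\|_q$ vanishes at $q=1$. Its derivative there is
\[\mathcal H(\mu_1^*\mid\mu)-\tfrac12\mathcal H(\mu^*\mid\mu\otimes\mu).\]
Negativity of this quantity is the condition of~\cite{DKZ}, which explains the form of (E). In our symmetric setting the quantity is minus half the mutual information of $\mu^*$. It is negative, because $\sigma(a,a)+\sigma(b,b)>2\sigma(a,b)$ for $a\ne b$. So for every $\delta$ the criterion~\eqref{eq:crit} holds for all large $\Delta$. If the entries of $\sigma$ have greatest common divisor one, then some ungapped alignment has score $1$, and it is optimal for large $\Delta$. This gives the second part of (A), with $V_0$ empty.

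\subsubsection{Nucleotide scores}
Take four equally likely letters, with one score for equal letters and one for unequal letters. Then $\varphi_\theta$ is constant. The following schemes are commonly used with BLAST, the last one after division by two.
\begin{center}
\begin{tabular}{cccc|cc}
equal & unequal & $\Delta$ & $\delta$ & $\theta$ & left side of~\eqref{eq:crit}\\\hline
$2$ & $-3$ & $5$ & $2$ & $1/2$ & $<0.94$\\
$1$ & $-3$ & $5$ & $2$ & $1$ & $<0.72$\\
$2$ & $-4$ & $0$ & $5$ & $1/2$ & $<0.93$
\end{tabular}
\end{center}
In each row $\varphi_\theta<1<e^2/4<\varphi_{2\theta}$, so that $\theta\in(\lambda_0/2,\lambda_0)$. The pairs $(aaa,aab)$, $(a,a)$ and $(aaaa,aaa)$, respectively, have score $1$. Hence all our assumptions are satisfied.

\subsection{The Gumbel law}
\begin{theorem}\label{thm:gumbel}
Assume {\rm(A), (L)} and {\rm(E)}, and let $K$ be as in~\eqref{eq:K}. If $m,n\to\infty$ with $\log m/\log n\to1$, then
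\[\sup_{x\in\Z}\big|\p(H_{m,n}<x)-\exp(-Kmne^{-\lambda x})\big|\to0.\]
\end{theorem}
\begin{proof}
By monotonicity we may assume that $mne^{-\lambda x}$ stays bounded away from $0$ and $\infty$. Cut both sequences into blocks of $D=x^2$ letters. This gives $\lfloor m/D\rfloor\lfloor n/D\rfloor$ squares. Consider the pairs $(v,w)$ with $G(v,w)\ge x$ that lie in no single square. By~\eqref{eq:Z}, those with $|w-v|>Cx$ have expected number $o(1)$ if $C$ is large. The others start at one of $o(mn)$ sites, and by Theorem~\ref{thm:main} each site contributes $O(e^{-\lambda x})$. So it suffices to study the events $A_{kl}$ that the local score in the square $(k,l)$ is at least $x$.

Let $\psi_k=\p(A_{kl}\mid X)$ and $\psi'_l=\p(A_{kl}\mid Y)$. A path of score at least $x$ uses at least $cx$ letters. Markov's inequality and (E) therefore give $\|\psi_k\|_q\le e^{-(\theta+b)x}$ for some $b\in(0,\lambda/2)$ and large $x$. With $\tau=e^{-(\lambda/2+b)x}$ we obtain
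\[\p(A_{kl},\psi_k>\tau)\le\tau^{1-q}\e\psi_k^q\le e^{-(\lambda+b)x},\]
and likewise for $\psi_l'$. Let $I_{kl}$ be the indicator of $A_{kl}\cap\{\psi_k\le\tau,\psi'_l\le\tau\}$, and let $N=\sum I_{kl}$. With probability tending to one, $N=0$ if and only if no $A_{kl}$ occurs. By Corollary~\ref{cor:box}, $\e N=Kmne^{-\lambda x}+o(1)$.

Each $I_{kl}$ is independent of the family of indicators outside its row and column. For another indicator $I'$ in this row or column, conditioning on the common block gives $\e I_{kl}I'\le\tau\p(A_{kl})$. Also $\p(A_{kl})\le\tau$. The Chen--Stein bound~\cite[Thm.~1]{AGG} estimates $|\p(N=0)-e^{-\e N}|$ by the sum of $\e I_{kl}\,\e I'$ over all such neighbours, including $I'=I_{kl}$, plus the sum of $\e I_{kl}I'$ over distinct neighbours. Both sums are $O((m+n)\tau)$. This tends to zero because $m+n=e^{(\lambda/2+o(1))x}$.
\end{proof}

\section{Proofs}\label{sec:proofs}
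We assume (A), (L) and (E). In this section $T$ is a large integer and $\ell=\lceil\log^2T\rceil$. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. We fix an optimal path for each pair $\om$, and define the tilted weights
\[W(\om)=\mu(\om)e^{\lambda G(\om)},\qquad M(s)=\sum_{G(\om)=s}W(\om),\quad s\in\Z.\]
From~\eqref{eq:Z} we get
\begin{equation}\label{eq:long}
\sum_{G(\om)\le s,\ |\om|\ge N}W(\om)\le Ce^{\lambda s/2-cN},\qquad M(s)\le C(1+s^2).
\end{equation}
Pairs with $G(\om)<-\ell$ or $|\om|>C(|G(\om)|+\ell)$ thus have negligible weight, and we discard them when convenient.

For a lower bound let $a_N=\sum_{|v|=N}Z_v(\lambda)$. The Lipschitz property gives $a_{N+N'}\le Ca_Na_{N'}$ with $C\geq1$. Hence $Z_v(\lambda)^N\le a_{N|v|}\le(Ca_N)^{|v|}$, and $\Lambda(\lambda)=0$ forces $Ca_N\ge1$. Since $G(\om)\le C|\om|$, it follows that
\begin{equation}\label{eq:lower}
\sum_sM(s)e^{-\beta s}\ge c/\beta\qquad\text{for small }\beta>0.
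\end{equation}

\subsection{Two paths}
\begin{lemma}\label{lem:op}
Regard $e^{\lambda G(0,v)/2}$ as a kernel between the $L^2$ spaces of its $X$-letters and its $Y$-letters. Its Hilbert--Schmidt norm is at most $1$, and its operator norm is at most $Ce^{-c|v|}$.
\end{lemma}
\begin{proof}
The first claim is~\eqref{eq:Z}. Let $f(X),g(Y)\ge0$ have unit $L^2$ norm. Put $k=e^{\theta G(0,v)}$, $q'=q/(q-1)$ and $r=q/(2q+2)$. Then
\[e^{\lambda G(0,v)/2}fg=(kf^{2/q'})^{r}(kg^{2/q'})^{r}(f^2g^2)^{1-2r}.\]
By (E) we have $\e kf^{2/q'}\le\|\e(k\mid X)\|_q\le Ce^{-c|v|}$, and by symmetry the same is true for $g$. Now apply H\"older's inequality.
\end{proof}

Let $R$ be a large integer and $c_0>0$ a small number, both chosen in the next lemma. A path $\pi=(\pi_0,\dots,\pi_N)$ with $\pi_0=0$ is \emph{bad} if there are $0\le a\le b\le N$ and a possibly empty path $\gamma$ such that:
\begin{itemize}
\item[(i)] $\gamma$ starts within distance $T^3$ of $0$, and all its vertices are at distance more than $2R$ from $\pi$;
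\item[(ii)] the vertices of $\gamma$ are $\ge\pi_a-(2R,2R)$ unless $a=0$, and $\le\pi_b+(2R,2R)$ unless $b=N$;
\item[(iii)] $\gamma$ and the subpath $\pi[a,b]$ have $t\ge\ell$ steps in total, and $S(\gamma)\ge S(\pi[a,b])-c_0t$.
\end{itemize}
Otherwise $\pi$ is \emph{good}. Taking $\gamma$ empty we see that
\begin{equation}\label{eq:growth}
\text{a subpath of a good path with $t\ge\ell$ steps has score above $c_0t$.}
\end{equation}
In particular, such a subpath advances by at least $ct$ in each coordinate.

\begin{lemma}\label{lem:bad}
One can choose $R$ and $c_0$, independently of $T$, so that
\[\sum_{|z|\le T^2}\e\max\{e^{\lambda S(\pi)}:\pi\text{ is a bad path from $0$ to $z$}\}\]
is negligible. Here $\max\emptyset=0$.
\end{lemma}
\begin{proof}
Cut $\pi[a,b]$ and $\gamma$ into pieces of $R$ steps, the last piece of each being possibly shorter. To a piece from $v$ to $w$ attach the factor $e^{\lambda G(v,w)/2}$. Let $\Phi,\Phi'$ be the products of these factors along the two paths. Put $z_-=(\pi_a-(2R,2R))\vee0$ and $z_+=(\pi_b+(2R,2R))\wedge z$. By~\eqref{eq:cut} and (iii),
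\begin{equation}\label{eq:three}
e^{\lambda S(\pi)}\le C_R\,e^{\lambda c_0t/2+\lambda\Delta t/R}\cdot e^{\lambda G(0,z_-)}\cdot\Phi\Phi'\cdot e^{\lambda G(z_+,z)}.
\end{equation}
Fix $z,\pi_a,\pi_b$ and the endpoints of all pieces. By (ii) the last three factors in~\eqref{eq:three} are independent, and the outer two have mean at most $1$. We claim that $\e\Phi\Phi'\le C_Re^{-c_1t}$ for all large $R$, where $c_1>0$ does not depend on $R$.

Suppose that $\Phi$ has $n$ pieces and $\Phi'$ at most $n$; the opposite case is symmetric. Then $n\ge t/(2R)$. Call pieces of different paths $X$-neighbours if they share an $X$-letter, and similarly for $Y$. By (i) no two pieces are neighbours in both senses. The pieces of one path use disjoint intervals of letters, so there are at most $2n$ neighbouring pairs of each kind. Hence at least $n/2$ pieces of $\Phi$ have at most $8$ neighbours.

Label the pieces of $\Phi'$ by $X$ or $Y$ using fair coins. Select a piece of $\Phi$ if all its $X$-neighbours are labelled $X$ and all its $Y$-neighbours are labelled $Y$. On average at least $n/2^9$ pieces are selected, and we fix a labelling that achieves this. Let $\mathcal G$ be generated by all letters outside the selected pieces. Given $\mathcal G$, the variable $\Phi'$ is a function of the selected $X$-letters times a function of the selected $Y$-letters. Operator norms multiply under tensor products, so Lemma~\ref{lem:op} gives
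\[\e(\Phi\Phi'\mid\mathcal G)\le(Ce^{-cR})^{n/2^9-1}\,\Phi_0\,\e(\Phi'^2\mid\mathcal G)^{1/2},\]
where $\Phi_0$ is the product over the unselected pieces. Since $\e\Phi_0^2\le1$ and $\e\Phi'^2\le1$, the claim follows from the Cauchy--Schwarz inequality.

For given $t$ there are at most $T^C(t+1)(R+1)^{2(t/R+2)}$ choices of the points fixed above. Take $c_0=c_1/(2\lambda)$ and then $R$ large. The sum in the lemma is then at most $C_RT^C\sum_{t\ge\ell}(t+1)e^{-c_1t/2}$, which is negligible.
\end{proof}

From now on $R$ and $c_0$ are fixed.

\begin{lemma}\label{lem:shadow}
Let $\pi$ be a good path from $0$ to $z$ with $N\ge\ell$ steps. Let $\mathcal S\ni0$ and $\mathcal E\ni z$ be rectangles, possibly single points, contained in $[-T^3,T^3]^2$. Let $\gamma$ have maximal score among the paths from $\mathcal S$ to $\mathcal E$. Then $\gamma$ stays within distance $C\ell$ of $\pi$, and its endpoints are within $C\ell$ of $0$ and $z$. Moreover, among any $\ell$ consecutive vertices of $\pi$ there is one within $2R$ of $\gamma$.
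\end{lemma}
\begin{proof}
Call a vertex of $\gamma$ near if it is within $2R$ of some $\pi_a$, and assign to it such an index $a$. There is a near vertex, for otherwise $S(\gamma)\ge S(\pi)$ would make $\pi$ bad.

Let $v\le w$ be successive near vertices with indices $a,b$, and let $\gamma^\circ$ be the part of $\gamma$ strictly between them. If $b<a$, monotonicity of both paths gives $\|w-v\|\le4R$ and $a-b\le8R$. If $a\le b$, optimality of $\gamma$ gives
\[S(\gamma^\circ)\ge G(v,w)-C\ge S(\pi[a,b])-C.\]
As $\pi$ is good, $\gamma^\circ$ and $\pi[a,b]$ have fewer than $\ell$ steps in total.

The same conclusion holds, with $a=0$, for the part of $\gamma$ before its first near vertex $w$. Indeed, this part may be replaced by an optimal path from $w\wedge0$ to $w$, and $w\wedge0$ lies in $\mathcal S$ and within $2R$ of $0$. The part after the last near vertex $v$ is handled with $v\vee z$ and $b=N$. Thus the indices start below $\ell$, end above $N-\ell$ and change by less than $\ell$ at a time, while the parts of $\gamma$ between them have at most $\ell+1$ steps. All assertions follow.
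\end{proof}

\begin{lemma}\label{lem:apriori}
As $s\to\infty$ we have $M(s)\le s^{o(1)}$.
\end{lemma}
\begin{proof}
Take $T=s$ and fix $k$; constants in this proof may depend on $k$. By independence,
\[M(s)^k=e^{\lambda ks}\,\e\#\{0=z_0\le z_1\le\dots\le z_k:\ G(z_{r-1},z_r)=s\text{ for all }r\}.\]
For each such chain let $\pi$ be the concatenation of the $k$ optimal paths, so that $S(\pi)\ge ks$. By~\eqref{eq:long} we may assume $|z_k|\le Cs$. There are then polynomially many chains, so by Lemma~\ref{lem:bad} we may also assume that $\pi$ is good.

Fix the letters and $z=z_k$, and let $\gamma$ be optimal from $0$ to $z$. By Lemma~\ref{lem:shadow} it passes within $C\ell$ of every $z_r$, whence $G(0,z)\le ks+C\ell$. By superadditivity, $G(0,\pi_a)=S(\pi[0,a])+O(\ell)$ for every $a$. In particular $G(0,z_r)=rs+O(\ell)$.

Let $(z_r')$ be another good chain ending at $z$. The point $z_r'$ is within $C\ell$ of $\gamma$, and so within $C\ell$ of some $\pi_a$. Then $S(\pi[0,a])=G(0,z'_r)+O(\ell)=rs+O(\ell)$. The part of $\pi$ between $\pi_a$ and $z_r$ therefore has score $O(\ell)$, and by~\eqref{eq:growth} it has $O(\ell)$ steps. Thus $\|z_r'-z_r\|\le C\ell$, and at most $C\ell^{2k}$ good chains end at $z$. Consequently
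\[M(s)^k\le1+C\ell^{2k}\sum_{|z|\le Cs}Z_z(\lambda)\le C\ell^{2k}s^2.\]
Since $k$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Patterns and splitting}
Assumption (A) implies that for every pair $\om$ and letter $a$,
\begin{equation}\label{eq:greedy}
G(\om\,(a,a))=G((a,a)\,\om)=G(\om)+\sigma(a,a).
\end{equation}
Indeed, if both final letters $a$ are unmatched, matching them improves the score. If one is matched to an earlier letter $b$, then the other ends a gap. Matching the two letters $a$ instead replaces $\sigma(a,b)$ by $\sigma(a,a)$ and shifts the gap by one place, at no extra cost. So some optimal alignment matches the final letters. The argument for initial letters is the same.

Let $J=\lfloor\varepsilon\log T\rfloor$, with $\varepsilon>0$ chosen below. A \emph{pattern} is a formal product
\[P=(u,u)\,V\,(u',u'),\]
where $u,u'$ are words of length $J$ and $V\in\{V_0,V_1\}$. Let $\alpha$ be the law of $P$ when the letters of $u,u'$ are i.i.d.\ with law $\mu$, and $V$ is uniform and independent of them. The two \emph{diagonals} of $P$ consist of the steps that match a letter of $u$, respectively $u'$, with its own copy. A path is \emph{captured} by $P$ if it contains a step of each diagonal. Cutting just after these two steps and using~\eqref{eq:greedy}, we see that
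\begin{equation}\label{eq:add}
G(\om_-P\om_+)=G(\om_-)+G(P)+G(\om_+)
\end{equation}
whenever some optimal path for $\om_-P\om_+$ is captured. Write $G^*(\om_-,P,\om_+)$ for the best score of a path for $\om_-P\om_+$ that is not captured. The \emph{weight} of the triple $(\om_-,P,\om_+)$ is $W(\om_-)\alpha(P)W(\om_+)$.

\begin{lemma}\label{lem:pattern}
There is $c_2>0$, not depending on $\varepsilon$, such that the triples with $|\om_\pm|\le5\ell$ and
\begin{equation}\label{eq:escape}
G^*(\om_-,P,\om_+)\ge G(\om_-)+G(P)+G(\om_+)-4\Delta
\end{equation}
have total weight at most $\ell^Ce^{-c_2J}$.
\end{lemma}
\begin{proof}
For small $d>0$ call $P$ generic if every uncaptured path inside the rectangle of $P$ has score at most $G(P)-dJ$. Here the endpoints are arbitrary and the path may be empty. We first show that non-generic patterns have $\alpha$-probability at most $Ce^{-cJ}$.

Let $\Sigma$ be half the sum of $\sigma(a,a)$ over all letters $a$ of $P$, so that $G(P)=\Sigma+O(1)$. By (A), a path has score at most $\Sigma-k/2$, where $k$ counts the letters of $P$ that it does not match with an equal letter. A path violating genericity thus has $k\le3dJ$ for large $J$. These $k$ letters determine how the remaining ones are matched. So there are at most $e^{d'J}$ possible matchings, where $d'\to0$ as $d\to0$. A matching that avoids one of the diagonals imposes at least $J/2$ equalities between distinct random letters, and each letter occurs in at most two of them. At least $J/6$ of the equalities involve disjoint letters, so their probability is at most $(\sum_a\mu(a)^2)^{J/6}$. The assertion follows for small $d$. By~\eqref{eq:Z}, non-generic patterns contribute at most $\ell^Ce^{-cJ}$ to the total weight.

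Now let $P$ be generic. Cut an uncaptured path at its first visits to the four lines bounding the rectangle of $P$. Apart from at most one central part, which lies in this rectangle, each part avoids the $X$-letters or the $Y$-letters of $P$. Fix $V$, the lengths of the words in $\om_\pm$ and the cut points; there are at most $\ell^C$ choices. Write the product of $e^{\lambda G/2}$ over the non-central parts as $\Phi_X\Phi_Y$, where $\Phi_X$ does not involve the $Y$-letters of $P$ and $\Phi_Y$ does not involve its $X$-letters. On the event~\eqref{eq:escape}, for some choice of cut points,
\[e^{\lambda(G(\om_-)+G(\om_+))}\le Ce^{-\lambda dJ/2}\,e^{\lambda(G(\om_-)+G(\om_+))/2}\,\Phi_X\Phi_Y.\]
Under $\alpha$, given $V$, each of the two words of $P$ has bounded density with respect to i.i.d.\ letters. By the Cauchy--Schwarz inequality, the $\alpha$-mean of $\Phi_X\Phi_Y$ is therefore at most $C\,\e(\Phi_X^2\Phi_Y^2\mid\om_\pm)^{1/2}$, where now all letters are independent with law $\mu$. A second application of this inequality, together with~\eqref{eq:Z}, bounds the mean of the right side of the display by $Ce^{-\lambda dJ/2}$.
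\end{proof}

Fix $\varepsilon$ so small that $W(P)\ge T^{-1/4}$ for all patterns and large $T$. Then fix $\eta\in(0,1/100)$ with $14\eta\le c_2\varepsilon$, and put
\[L=T^{1-\eta},\qquad h(P)=\frac{\alpha(P)}{L\,W(P)}\le T^{-1/2}.\]
A \emph{mark} of $\om$ is a factorization $\om=\om_-P\om_+$ satisfying~\eqref{eq:add}. Let $\Pi(\om)$ be the product of $1-h(P)$ over all marks of $\om$. It is the probability that no mark is kept when each is kept independently with probability $h(P)$. By superadditivity,
\begin{equation}\label{eq:inherit}
\text{if }G(\om\om')=G(\om)+G(\om'),\text{ then marks of $\om$ and $\om'$ give marks of $\om\om'$.}
\end{equation}
Place $\om$ between $0$ and the appropriate point $z$, and draw all other letters independently from $\mu$. Let $\chi^{ij}(\om)$ be the indicator of $E^{ij}(z,\sqrt T)$. Define
\[M^{ij}(s)=\sum_{G(\om)=s}W(\om)\,\e\chi^{ij}(\om),\qquad F^{ij}(s)=\sum_{G(\om)=s}W(\om)\Pi(\om)\,\e\chi^{ij}(\om),\]
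and $f^{ij}=L^{-1}\bar\alpha*F^{ij}$, where $\bar\alpha$ is the law of $G(P)$ under $\alpha$. Note that $M^{00}=M$ and that $\bar\alpha$ is supported in $[0,CJ]$. We write $F=F^{00}$ and $f=f^{00}$, so that $F^{ij}\le F\le M$.

\begin{prop}\label{prop:split}
Uniformly in $s\le T^{1+2\eta}$,
\begin{align}
M^{ij}(s)&=F^{ij}(s)+(f^{i0}*M^{0j})(s)+O(T^{-10\eta}),\label{eq:first}\\
M^{ij}(s)&=F^{ij}(s)+(M^{i0}*f^{0j})(s)+O(T^{-10\eta}).\label{eq:last}
\end{align}
\end{prop}
\begin{proof}
Consider the triples with $G(\om_-)+G(P)+G(\om_+)=s$, together with independent outside letters. By Lemma~\ref{lem:apriori} and~\eqref{eq:long}, their total weight is at most $T^{1+2\eta+o(1)}$. Put $\om=\om_-P\om_+$, let $v_-\le v_+$ be the corners of $P$, and let $\pi$ be the concatenation of the three optimal paths. A \emph{rival} is a path attaining the maximum in one of the four optimization problems that define the $\chi^{ij}(\om)$. Call the triple \emph{sound} if $G(\om_\pm)>T^{2/3}$, the path $\pi$ is good, and every rival is captured by $P$.

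\emph{Step 1: unsound triples.}
By Lemma~\ref{lem:apriori} the first requirement fails with weight at most $T^{2/3+o(1)}$. The second fails with negligible weight, by Lemma~\ref{lem:bad} and $\alpha(P)\le T^{1/4}W(P)$. Suppose that both hold and that a rival $\gamma$ is not captured.

By Lemma~\ref{lem:shadow}, $\gamma$ has a vertex $w_-$ within $2R$ of a vertex of $\pi$ lying between $\ell$ and $2\ell$ steps before $v_-$. It has a similar vertex $w_+$ after $v_+$. By~\eqref{eq:growth} and $G(\om_\pm)>T^{2/3}$, we have $0\le w_-\le v_-$ and $v_+\le w_+\le z$. Cutting at these points gives $\om_-=\om_-'\om_-''$ and $\om_+=\om_+''\om_+'$ with
\[|\om_\pm''|\le5\ell,\qquad G(\om_\pm)=G(\om_\pm')+G(\om_\pm'')+O(1).\]
The part of $\gamma$ between $w_-$ and $w_+$ has score at least $G(w_-,w_+)-4\Delta$. Hence $(\om_-'',P,\om_+'')$ satisfies~\eqref{eq:escape}. Also $G(\om_-')+G(\om_+')=s+O(\ell)$. By Lemmas~\ref{lem:apriori} and~\ref{lem:pattern} such triples have weight at most $e^{-c_2J}T^{1+2\eta+o(1)}$. Altogether the unsound triples have weight $O(LT^{-10\eta})$.

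\emph{Step 2: sound triples.}
A sound triple is a mark of $\om$. For all admissible $(v,w)$ in any of the four problems we have $v\le v_-$, $w\ge v_+$ and
\[G(v,w)\ge G(v,v_-)+G(P)+G(v_+,w).\]
By~\eqref{eq:add}, equality holds for every maximizer. The set of maximizers is therefore the product of the sets of maximizers of $G(\cdot,v_-)$ and $G(v_+,\cdot)$. This gives
\begin{equation}\label{eq:chi}
\chi^{ij}(\om)=\chi^{i0}(\om_-)\chi^{0j}(\om_+),
\end{equation}
and the two factors depend on disjoint sets of letters.

Next we identify the marks of $\om$. By~\eqref{eq:inherit} they include those of $\om_\pm$. Conversely, suppose that $\om_-=\om_1P_1\om_2$ and that $P_1$ gives a mark of $\om$. Concatenating optimal paths for $\om_1$, $P_1$ and $\om_2P\om_+$ produces a rival, which is captured by $P$. So $G(\om_2P\om_+)=G(\om_2)+G(P)+G(\om_+)$. It follows that $G(\om_-)=G(\om_1)+G(P_1)+G(\om_2)$, that is, $P_1$ gives a mark of $\om_-$. The same argument applies to $\om_+$.

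The corners of any remaining mark lie on a rival, hence within $C\ell$ of $\pi$. Its pattern is contained in neither of the rectangles of $\om_\pm$, so by~\eqref{eq:growth} it is within $C\ell$ of $P$. There are thus $O(\ell^2)$ remaining marks.

\emph{Step 3: decomposition.}
Order the marks of $\om$ by the first coordinate of their lower corner, breaking ties arbitrarily, and let $P_1,P_2,\dots$ be their patterns. Then
\[1=\Pi(\om)+\sum_kh(P_k)\prod_{r<k}(1-h(P_r)).\]
Multiply by $W(\om)\chi^{ij}(\om)$, take expectations and sum over $G(\om)=s$. The first term gives $F^{ij}(s)$. For a mark, $W(\om)h(P)$ is $L^{-1}$ times the weight of the triple. By Step 1 we may keep only sound triples, with an error $O(T^{-10\eta})$. For these,~\eqref{eq:chi} holds, and by Step 2 the product over earlier marks equals $\Pi(\om_-)(1+O(\ell^2T^{-1/2}))$. Replacing it by $\Pi(\om_-)$ costs at most $T^{3\eta-1/2+o(1)}$. Finally we add the unsound triples back, now with the factor $\Pi(\om_-)\chi^{i0}(\om_-)\chi^{0j}(\om_+)$. This proves~\eqref{eq:first}. Reversing the order of the marks proves~\eqref{eq:last}.
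\end{proof}

\subsection{The renewal equation}\label{sec:renewal}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $B=T^{\eta/200}$. By Lemma~\ref{lem:apriori}, $M(s)\le B$ for $s\le T^2$ and large $T$. We write $|f|=\sum_sf(s)$, and similarly for other sequences.

\emph{Step 1: the mass and support of $f$.}
Let $\beta=T^{-1-\eta}$, and let a tilde denote summation against $e^{-\beta s}$. By~\eqref{eq:long}, the values $s<-\ell$ and $s>T^{1+2\eta}$ contribute negligibly to these sums. So~\eqref{eq:first} yields
\[\tilde M(1-\tilde f)=\tilde F+O(T^{-10\eta}/\beta).\]
Here $\tilde M\ge c/\beta$ by~\eqref{eq:lower}, and $\tilde F=(1+o(1))L\tilde f$. We deduce in turn that $\tilde f\le2$, that $\tilde F\le3L$, and that $\tilde f=1+O(T^{-2\eta})$.

An optimal path of large score $s$ has at least $cs$ vertices that follow a match and have partial score in $[s/3,2s/3]$. Cutting at any of them gives $\om=\om'\om''$ with additive scores. By~\eqref{eq:inherit}, $\Pi(\om)\le\Pi(\om')\Pi(\om'')$. Hence
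\begin{equation}\label{eq:F}
F(s)\le\frac Cs\sum_{s/3\le r\le2s/3}F(r)F(s-r).
\end{equation}
For $s\le1/\beta$ the right side is at most $(CL/s)\max_{s/3\le r\le2s/3}F(r)$. Iterating a fixed number $k$ of times gives $F(s)\le C_kB^{1-k}$ for $BL\le s\le1/\beta$. By~\eqref{eq:F} and induction this bound, for $k\ge2$, extends to all $s>1/\beta$. So $\sup_{s\ge BL}F(s)$ is negligible.

We now restrict all $F^{ij}$ to $[-\ell,BL]$ and modify the $f^{ij}$ accordingly. This changes $\tilde f$,~\eqref{eq:first} and~\eqref{eq:last} negligibly. Then $|f|=1+O(BT^{-2\eta})$. The probability $g=f/|f|$ is supported in $[-\ell,2BL]$ and satisfies $g\le CB/L$. Moreover,
\begin{equation}\label{eq:ren}
M(s)=F(s)+(g*M)(s)+O(B^2T^{-2\eta}),\qquad s\le6T.
\end{equation}

\emph{Step 2: smoothness of $M$.}
We claim that the characteristic function of $g$ satisfies
\begin{equation}\label{eq:cf}
1-|\hat g(\xi)|\ge cB^{-4}\min\{1,L^2\xi^2\},\qquad|\xi|\le\pi.
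\end{equation}
Let $d>0$ be a small constant. By~\eqref{eq:greedy} and the choice of $V_0,V_1$ we have $|\hat g(\xi)|\le|\cos(\xi/2)|$. This settles the case $|\xi|\ge dB^{-2}$. For $0<|\xi|<dB^{-2}$, choose $\phi$ such that
\[1-|\hat g(\xi)|=\sum_sg(s)(1-\cos(\xi s-\phi)),\]
and put $y=dB^{-2}\min\{1,L|\xi|\}$. The number of integers $s\in[-\ell,2BL]$ for which $\xi s-\phi$ is within $y$ of $2\pi\Z$ is at most
\[(BL|\xi|+2)(2y/|\xi|+1)\le CdL/B+2.\]
For small $d$ these points carry at most half of the mass of $g$, and~\eqref{eq:cf} follows.

Let $k=\lfloor T^{\eta/2}\rfloor$ and $|t|\le2BL$. The difference $g^{*k}(\cdot+t)-g^{*k}$ is supported on $O(kBL)$ points. By the Cauchy--Schwarz inequality, Plancherel's identity and~\eqref{eq:cf}, the square of its $\ell^1$ norm is at most
\[CkBL\int_{-\pi}^{\pi}t^2\xi^2|\hat g(\xi)|^{2k}\,\mathrm d\xi\le CB^9k^{-1/2}.\]
Since $kBL=o(T)$, iteration of~\eqref{eq:ren} gives $M=g^{*k}*M+O(kB^2T^{-2\eta})$ on $[T/3,5T]$. Therefore
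\begin{equation}\label{eq:smooth}
M(s+t)=M(s)+O(B^6T^{-\eta/8}),\qquad T/2\le s\le9T/2,\quad|t|\le2BL.
\end{equation}

\emph{Step 3: convergence.}
For $s$ as in~\eqref{eq:smooth}, sum~\eqref{eq:ren} over all arguments up to $s$. Those below $-\ell$ contribute negligibly, and we obtain
\[\sum_tg(t)\Big(\sum_{r\le s}M(r)-\sum_{r\le s-t}M(r)\Big)=|F|+O(B^2LT^{-\eta}).\]
By~\eqref{eq:smooth} the left side equals $M(s)\sum_ttg(t)+O(B^7LT^{-\eta/8})$. The bounds on $g$ and on its support give $\sum_ttg(t)\ge cL/B$. Hence
\[M(s)=\kappa_T+O(B^8T^{-\eta/8}),\qquad \kappa_T=|F|\Big/\sum_ttg(t),\]
and the error is $O(T^{-c})$. Insert this into~\eqref{eq:last} with $i=0$, and then insert the result into~\eqref{eq:first}. As $|f^{ij}|\le2$, we get
\begin{equation}\label{eq:prod}
M^{ij}(s)=|f^{i0}|\,|f^{0j}|\,\kappa_T+O(T^{-c}),\qquad T\le s\le4T.
\end{equation}

For these $s$, the difference $M^{ij}(s)-e^{\lambda s}p^{ij}(s)$ is negligible. Indeed, by Lemma~\ref{lem:bad} we may assume that the optimal path is good. By Lemma~\ref{lem:shadow}, the radii $\sqrt T$ and $\sqrt s$ then give the same maximizers. So the sequence $e^{\lambda s}p^{ij}(s)$, which does not depend on $T$, oscillates by $O(T^{-c})$ on $[T,4T]$. Summing over dyadic $T$ shows that it converges to a limit $\kappa^{ij}$ at rate $O(s^{-c})$. By~\eqref{eq:lower} we have $\kappa:=\kappa^{00}>0$. By~\eqref{eq:prod}, $\kappa^{00}\kappa^{11}=\kappa^{10}\kappa^{01}$. We set $\kappa_-=\kappa^{10}/\kappa$ and $\kappa_+=\kappa^{01}/\kappa$; both lie in $[0,1]$.

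\emph{Step 4: positivity.}
Take $s=T$, and suppose that $G(0,z)=s$ with a good optimal path. Consider the first maximizer of $G(v,w)$ over $\|v\|\le T$, $\|w-z\|\le T$. By Lemma~\ref{lem:shadow} it is within $C\ell$ of $(0,z)$, and so it is a peak with height in $[s,s+C\ell]$. Translation invariance and Lemma~\ref{lem:bad} now give
\[p^{00}(s)\le C\ell^4\sum_{r\ge s}p^{11}(r)+o(e^{-\lambda s}).\]
If $\kappa^{11}$ were zero, this would imply $\kappa\le C\ell^4T^{-c}+o(1)$, which is impossible. Thus $\kappa_-\kappa_+>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:box}]
Take $T=x$, and consider the pairs $v\le w$ in $[0,D]^2$ with $G(v,w)\ge x$. Call such a pair regular if $G(v,w)\le2x$, $|w-v|\le Cx$, both points are at distance at least $x$ from the boundary, and the optimal path is good after translation by $-v$. By Theorem~\ref{thm:main},~\eqref{eq:long} and Lemma~\ref{lem:bad}, the expected number of irregular pairs is $o(D^2e^{-\lambda x})$.

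Apply Lemma~\ref{lem:shadow} with both rectangles equal to the square. It shows that a regular pair is a peak if and only if it is the first maximizer of $G$ in the square. Hence $\p(H_{D,D}\ge x)$ equals the expected number of regular peaks up to $o(D^2e^{-\lambda x})$. By the same three estimates this number is $(1+o(1))D^2\sum_{s\ge x}p^{11}(s)$, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\section{The entropy condition}\label{sec:rest}
Condition (E) was used twice. In Theorem~\ref{thm:gumbel} it prevents one unusual segment from scoring highly against many segments of the other sequence, as in the ungapped case. In Theorem~\ref{thm:main} it enters only through the decay of the operator norm in Lemma~\ref{lem:op}. That theorem and Corollary~\ref{cor:box} therefore hold whenever (A), (L) and this decay hold.

We do not know whether (A) and (L) imply (E). The criterion~\eqref{eq:crit} replaces a maximum over alignments by a sum, which is wasteful when gaps are cheap. In particular, we have not verified (E) for the customary protein scheme, BLOSUM62 with $\Delta=11$ and $\delta=1$. For such schemes Theorem~\ref{thm:gumbel} reduces the conjecture, within the logarithmic phase, to the moment bound (E).

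\end{document}
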